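# The geometric McKay correspondence for Hilbert schemes of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_n$ act on $\mathbb C^{2n}$. We prove that the derived McKay equivalence sends every irreducible representation, placed at the origin, to a shifted Cohen–Macaulay sheaf on $\mathrm{Hilb}^n(\mathbb C^2)$. We determine the shift, the support and the multiplicities. This is the analogue of the Cautis–Logvinenko conjecture for the symmetric groups, in unbounded dimension. We also prove a vanishing conjecture of Carlsson and Mellit.

## 1. Introduction

Let $G\subset SL_m(\mathbb C)$ be finite. Suppose that $G$-Hilb is a crepant resolution of $\mathbb C^m/G$ and that the Bridgeland–King–Reid functor [BKR] is an equivalence, with inverse $\Psi$. Cautis and Logvinenko [CL] proposed $\rho\mapsto\operatorname{Supp}\Psi(\mathcal O_0\otimes\rho)$ as the geometric McKay correspondence. The central question is whether the complex $\Psi(\mathcal O_0\otimes\rho)$ is a shift of a single sheaf.

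### Previous results

For $m=2$ the answer is yes, by Kapranov–Vasserot [KV]. For $m=3$ and nontrivial $\rho$, it was proved for abelian groups in [CL, CCL], and for all groups by Craw–Lin–Yamagishi [CLY].

In higher dimension the fundamental example is $W=S_n$ acting on $\mathbb C^{2n}$. Haiman [H1, H2] proved that $W$-Hilb is $\mathbf H=\mathrm{Hilb}^n(\mathbb C^2)$ and that $R\Gamma(\mathcal P\otimes-)$ is an equivalence, where $\mathcal P$ is the Procesi bundle. He also proved Cohen–Macaulayness and a vanishing theorem for the punctual Hilbert scheme, which corresponds to the sign representation.

For a general irreducible representation $V_\lambda$, a numerical consequence of concentration in one degree is known. Tensoring by $\mathcal O(1)$ induces the operator $\nabla$ on symmetric functions. Bergeron–Garsia–Haiman–Tesler [BGHT] conjectured that $\nabla^ks_\lambda$ is Schur positive up to sign, and Blasiak–Haiman–Morse–Pun–Seelinger [BHMPS] proved this. The expectation that the sign comes from a homological degree goes back, I believe, to Haiman. Carlsson and Mellit made it precise as a vanishing conjecture for affine Springer fibres [CM, Conjecture A]. To my knowledge, both that conjecture and the concentration of $\Psi(\mathcal O_0\otimes V_\lambda)$ have remained open.

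### New results

For a partition $\lambda$ of $n$, let $a(\lambda)$, $d(\lambda)$ and $b(\lambda)$ count the boxes above, on and below the main diagonal. The trivial representation $V_{(n)}$ has $a=n-1$. Write $\lambda'$ for the transpose, $\mathfrak m=(x,y)$, and $Z\subset\mathbf H$ for the locus of subschemes supported at the origin.

**Theorem A.** *Let $d=d(\lambda)$. There is a Cohen–Macaulay sheaf $\mathcal F_\lambda$ of dimension $n-d$ on $\mathbf H$ such that*
$$\Psi(\mathcal O_0\otimes V_\lambda)\cong\mathcal F_\lambda[a(\lambda)].$$
*It is supported in $\{I\in Z: I\subset\mathfrak m^d\}$, and $\mathcal Ext^{n+d}(\mathcal F_\lambda,\mathcal O)\cong\mathcal F_{\lambda'}(1)$.*

Put $S=\mathbb C[x_1,\dots,x_n]$ and $R=S[y_1,\dots,y_n]$. Let $J\subset R$ be the ideal generated by the alternating polynomials. Let
$$M_k=H^0(\mathbf H,\mathcal P\otimes\mathcal P(k-1)),$$
with $R\rtimes W$ acting through the first factor.

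**Theorem B.** *Let $k\ge1$.*

1. *$H^i(\mathcal P\otimes\mathcal F_\lambda(k))=0$ for $i>0$. The bigraded $W$-module $H^0(\mathcal P\otimes\mathcal F_\lambda(k))$ has Frobenius series $(-1)^{a(\lambda)}\nabla^ks_\lambda$.*
2. *$V_\lambda$ occurs in $\operatorname{Tor}_i^R(M_k,\mathbb C)$ only for $i=b(\lambda)$. Conjecture A of [CM] holds.*
3. *$V_\lambda$ occurs in $\operatorname{Tor}^R_i(J^k,\mathbb C)$ only for $i=a(\lambda)$ if $k$ is odd, and only for $i=b(\lambda)$ if $k$ is even.*

To describe the supports, let $v=(v_1\ge\dots\ge v_d)$ be a partition of $n$ with $v_d\ge d$. Let $Z_v\subset Z$ be the closure of the set of ideals
$$(f_1f_2\cdots f_d,\ g)\subset\mathbb C[[x,y]],$$
where the $f_i$ define smooth branches with distinct tangents, and $g$ has intersection multiplicity $v_i$ with $f_i$.

**Theorem C.** *The $Z_v$ are distinct irreducible varieties of dimension $n-d$. For $d=d(\lambda)$, put $\alpha=(\lambda_i-d)_{i\le d}$ and $\beta=(\lambda'_i-d)_{i\le d}$. The cycle of $\mathcal F_\lambda$ is $\sum_vc_v[Z_v]$, where $c_v$ is the coefficient of $z_1^{v_1}\cdots z_d^{v_d}$ in*
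$$(z_1\cdots z_d)^d\,s_\alpha(z_1,\dots,z_d)\,s_\beta(z_1,\dots,z_d).$$

For example, every hook has cycle $[Z]$. The representation $V_{(2,2)}$ corresponds to the plane $\{\mathfrak m^3\subset I\subset\mathfrak m^2\}$, and $V_{(4,2)}$ has cycle $[Z_{(4,2)}]+[Z_{(3,3)}]$.

### Method

There are two main new ingredients. The first is that $V_\lambda$ cannot occur before step $b(\lambda)$ in the minimal resolution of a Garsia–Procesi ring (§3). The second is that $M_k/(y_1,\dots,y_n)M_k$ is filtered by these rings (§5). We prove this by stratifying an open part of an affine Springer fibre by the controllability indices of linear control theory. Duality and a bound on supports then force concentration in one degree (§6).

## 2. The Hilbert scheme

Let $X\subset\mathbf H\times\mathbb C^{2n}$ be the isospectral Hilbert scheme, so that $\mathcal P$ is the direct image of $\mathcal O_X$. We use the following facts. The first three are Haiman's [H1, H2].

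* **(P1)** $X$ is Cohen–Macaulay, and finite and flat over $\mathbf H$. The sign component of $\mathcal P$ is the ample bundle $\mathcal O(1)$. Multiplication followed by projection is a perfect pairing $\mathcal P\otimes\mathcal P\to\mathcal O(1)$.
* **(P2)** $X$ is the blow-up of $J$, and $\mathcal O(1)$ pulls back to $J\mathcal O_X$. It is flat over $S$ and over $\mathbb C[y_1,\dots,y_n]$. Where the points separate into groups, $X$ is the product of the isospectral schemes of the groups.
* **(P3)** $H^0(\mathcal P(k))=J^k\otimes\mathrm{sgn}^k$. The fibres of $\mathcal P$ at monomial ideals have the modified Macdonald polynomials as Frobenius series. The weights of $\mathcal O(1)$ at these points are the corresponding eigenvalues of $\nabla$.
* **(P4)** $H^i(\mathcal P\otimes\mathcal P(k-1))=0$ for $i>0$ and $k\ge1$ (Boixeda Alvarez–Losev [BL, §3]).

Theorems A and C need (P4) only for large $k$, where it is Serre vanishing.

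Decompose the Koszul complex as
$$\mathcal P\otimes^L_R\mathbb C=\bigoplus_\lambda V_\lambda\otimes\mathcal E_\lambda .$$
Each $\mathcal E_\lambda$ is supported in $Z$. We have $\Psi(M)=(\mathcal P^\vee\otimes_R^LM)^W$, and (P1) gives $\mathcal P^\vee\cong\mathcal P(-1)\otimes\mathrm{sgn}$. Together with self-duality of the Koszul complex, this gives
$$\Psi(\mathcal O_0\otimes V_\lambda)\cong\mathcal E_{\lambda'}(-1),\qquad \mathcal E_\lambda\cong R\mathcal Hom(\mathcal E_{\lambda'},\mathcal O)(1)[2n].\tag{1}$$

Stratify the locus of subschemes supported on the axis $y=0$ by the Jordan type $\mu$ of $y$ on $\mathbb C[x,y]/I$. The number of parts of $\mu$ is
$$\ell(I)=\dim\mathbb C[x,y]/(I,y),$$
which is upper semicontinuous on $\mathbf H$. We recall the description of the strata from [ES] and [N, Ch. 7].

The stratum $\mathcal L_\mu$ has dimension $n$. It is an affine-space bundle over $\prod_j\mathrm{Sym}^{m_j}\mathbb C$, where $m_j$ is the number of parts equal to $j$. Its general member is a disjoint union of curvilinear schemes of lengths $\mu_i$, transverse to the axis. Its punctual part $C_\mu=\mathcal L_\mu\cap Z$ is the fibre over zero, an affine space of dimension $n-\ell(\mu)$. The $C_\mu$ form a cell decomposition of $Z$.

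Near a transverse curvilinear scheme of length $m$, ideals have the form
$$\bigl(h(y),\ x-\phi(y)\bigr),\qquad h\text{ monic of degree }m,\quad\deg\phi<m.\tag{2}$$
In this chart $X$ is obtained by ordering the roots $y_i$ of $h$, and $x_i=\phi(y_i)$.

**Lemma 2.1.** *$\mathcal E_\lambda$ is supported in $\{I\in Z:I\subset\mathfrak m^{d}\}$, where $d=d(\lambda)$. This locus has dimension at most $n-d$.*

*Proof.* By (P1) and (P2), $\mathcal N=\mathcal P/(y_1,\dots,y_n)\mathcal P$ is Cohen–Macaulay, and $\mathcal P\otimes^L_R\mathbb C=\mathcal N\otimes^L_S\mathbb C$. The associated points of $\mathcal N$ are the generic points of the $\mathcal L_\mu$. By (2), its stalk at such a point is the permutation representation on $W/S_\mu$. Hence, on the open set $\{\ell<d\}$, only representations $V_\kappa$ with fewer than $d$ rows occur in $\mathcal N$.

The Koszul complex there involves only the representations
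$$V_\kappa\otimes\textstyle\bigwedge^j\mathbb C^n=\operatorname{Ind}_{S_j\times S_{n-j}}^W\bigl(V_\kappa\otimes(\mathrm{sgn}\boxtimes1)\bigr).$$
By Pieri's rule, each constituent is obtained from a partition with fewer than $d$ rows by adding fewer than $d$ vertical strips. It therefore does not contain the box $(d,d)$.

So $\mathcal E_\lambda$ is supported on the cells with $\ell\ge d$, which have dimension at most $n-d$. The same holds for every choice of linear coordinate $y$, which forces $I\subset\mathfrak m^d$. ∎

## 3. Resolutions of Garsia–Procesi rings

Let $\nu$ be a partition of $n$ with $l$ parts. The Garsia–Procesi ring $R_\nu$ is the cohomology ring of the Springer fibre of a nilpotent matrix of Jordan type $\nu$. Chern classes present it as a $W$-equivariant quotient of $S$, of dimension $n!/\prod\nu_i!$ [DP].

Its dual $R_\nu^*$ is the span of all derivatives of the Garnir polynomials in $z_1,\dots,z_n$, with $x_i$ acting as $\partial/\partial z_i$ [BG]. A Garnir polynomial is the product of the Vandermonde determinants on the columns of a tableau of shape $\nu$.

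**Proposition 3.1.** *$V_\lambda$ does not occur in $\operatorname{Tor}_i^S(R_\nu,\mathbb C)$ for $i<b(\lambda)$.*

*Proof.* Let $U$ be the space of polynomials in $z$ of degree less than $l$. Consider the Springer resolution for $GL(U)$,
$$\widetilde N=\{(e,U_\bullet):eU_j\subset U_{j-1}\},$$
and its dominant line bundle $\mathcal O(\nu)=\bigotimes_j(U_j/U_{j-1})^{-\nu_j}$. Put
$$D=H^0(\widetilde N,\mathcal O(\nu)\otimes U^{\otimes n})^{GL(U)}.$$
This is an $S\rtimes W$-module, with $x_i$ acting as $e$ on the $i$-th factor.

By Broer [Bro], $\mathcal O(\nu)$ has no higher cohomology, and the multiplicities in its space of sections are weight multiplicities. Thus $\dim D$ is the dimension of the $\nu$-weight space of $U^{\otimes n}$, namely $n!/\prod\nu_i!$.

The point $e=d/dz$, with the flag by degree, has dense orbit. Evaluation at this point embeds $D$ in $U^{\otimes n}\subset\mathbb C[z_1,\dots,z_n]$. The antisymmetrization maps
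$$\mathcal O(\nu)^{-1}=\bigotimes_j\det U_{\nu'_j}\longrightarrow U^{\otimes n}\otimes\mathcal O$$
evaluate to the Garnir polynomials. Comparing dimensions gives $D\cong R_\nu^*$.

On $\widetilde N$, let $K_\kappa$ be the $V_\kappa$-component of the Koszul complex $(U\xrightarrow{e}U)^{\otimes n}$, placed in homological degrees $0,\dots,n$. By Broer's vanishing, the $V_\kappa$-component of $D\otimes^L_S\mathbb C$ is $R\Gamma(\mathcal O(\nu)\otimes K_\kappa)^{GL(U)}$.

Let $j$ be the largest degree in which $K_\kappa$ has homology, if there is one. Take a generic point of the support of that homology sheaf. Let $c$ be its codimension and $r$ the corank of $e$ there. We make three observations.

* The derived fibre of $K_\kappa$ at this point has homology in degree $j+c$. Indeed, a nonzero finite-length module over a regular local ring of dimension $c$ has nonzero $\operatorname{Tor}_c$ with the residue field, and this corner term survives in the spectral sequence.
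* That fibre is the $V_\kappa$-component of $(\mathbb C^r\oplus\mathbb C^r[1])^{\otimes n}$, with scalars extended. It is nonzero in degree $m$ only if $\kappa$ contains a partition of $m$ with at most $r$ columns. Hence $j+c\le\kappa'_1+\dots+\kappa'_r$.
* A nilpotent orbit of type $\mu$ has codimension $\sum\mu_i'(\mu'_i-1)$ in the nilpotent cone. The Springer resolution is semismall, so $c\ge\binom r2$.

Therefore
$$j\le\sum_{i\le r}(\kappa'_i-i+1)\le b(\kappa)+d(\kappa).$$
Taking sheaf cohomology cannot raise homological degree. So $V_\kappa$ occurs in $\operatorname{Tor}_j^S(D,\mathbb C)$ only for $j\le b(\kappa)+d(\kappa)$.

Finally, $\operatorname{Tor}^S_i(R_\nu,\mathbb C)^*\cong\operatorname{Tor}^S_{n-i}(D,\mathbb C)\otimes\mathrm{sgn}$. If $V_\lambda$ occurs here, then $n-i\le b(\lambda')+d(\lambda')=n-b(\lambda)$. ∎

## 4. A topological model for $M_k$

We write $H_*^T$ for equivariant Borel–Moore homology with complex coefficients. Its *pure part* in degree $i$ is the part of lowest possible weight, $-i$. We use two standard facts from mixed Hodge theory.

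* Proper surjections induce surjections on pure parts.
* For a closed subvariety $Y'\subset Y$, the sequence $H_*^T(Y')\to H_*^T(Y)\to H_*^T(Y\setminus Y')\to0$ is exact on pure parts.

Let $V=\mathbb C^n$, $G=GL(V)$ and $L=V[[t]]$. Let $T$ be the diagonal torus, so $H_T^*(\mathrm{pt})=S$. Fix a diagonal matrix $s$ with distinct nonzero entries $s_i$.

For $k\geq1$, let $Y_k$ parametrize the chains of lattices
$$L\supset\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_n=t\Lambda_0,\qquad\dim\Lambda_{j-1}/\Lambda_j=1,\qquad t^ks\Lambda_j\subset\Lambda_j .$$
It is a disjoint union of projective varieties, indexed by the colength of $\Lambda_0$. Let $y_i$ act by multiplying the $i$-th coordinate by $t$. This is a closed embedding $Y_k\to Y_k$, so $H_*^T(Y_k)$ is an $R$-module.

**The Hessenberg paving.** Each $G[[t]]$-orbit of chains contains a chain fixed by $T$. Its stabilizer in $G$ is a Borel subgroup $B$. Put
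$$\mathfrak h=\{\xi\in\operatorname{End}V:t^k\xi\text{ preserves this chain}\}\supset\operatorname{Lie}B .$$
By Goresky–Kottwitz–MacPherson [GKM2], the intersection of the orbit with $Y_k$ is an iterated affine-space bundle over
$$\mathrm{Hess}_s=\{gB\in G/B:g^{-1}sg\in\mathfrak h\}.$$
This Hessenberg variety is smooth and projective, with finitely many $T$-fixed points. Hence $H_*^T(Y_k)$ is pure and free over $S$.

The $T$-fixed points of $Y_k$ are $y^m[w]$, for $m\in\mathbb N^n$ and $w\in W$, where $[w]$ is the chain $\Lambda_j=y_{w(1)}\cdots y_{w(j)}L$. Localization gives an embedding
$$H_*^T(Y_k)\subset\mathcal R=\bigoplus_{w\in W}\mathbb C(x_1,\dots,x_n)[y_1,\dots,y_n]\,[w].$$
Let $W$ act on $\mathcal R$ by permuting the variables and multiplying $w$ on the left. This is the monodromy action obtained by varying $s$, called the dot action in [CM].

The next identification is essentially known; see [GKM1, K, BL, CM]. We prove the form we need by the reduction to rank one used in [GKM1].

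**Proposition 4.1.** *$M_k\cong H_*^T(Y_k)$ as $R\rtimes W$-modules. They are free over $\mathbb C[y_1,\dots,y_n]$.*

*Proof.* We have $M_k=H^0(X\times_{\mathbf H}X,\mathcal O(k-1))$. Put $\delta=\prod_{i<j}(x_i-x_j)$. Where $\delta\neq0$, the fibre product is the disjoint union of the graphs $(p_i)\mapsto(p_{w(i)})$. Using (P2) on the first factor, a section gives a tuple $(f_w)$ in $R[\delta^{-1}]$. The map
$$(f_w)\longmapsto\delta^{-k}\sum_w\mathrm{sgn}(w)f_w[w]$$
is an $R\rtimes W$-linear embedding $M_k\subset\mathcal R$.

Both submodules of $\mathcal R$ are the intersections of their localizations at the height-one primes of $S$. For $H_*^T(Y_k)$ this follows from freeness. For $M_k$ it follows from flatness of $X\times_{\mathbf H}X$ over $S$. At a prime $\mathfrak p$ not containing $\delta$, both localizations equal $\bigoplus_wR_{\mathfrak p}[w]$.

It remains to treat the primes $(x_i-x_j)$, say $(x_1-x_2)$. There both modules split, over the cosets $\{w,(12)w\}$, into copies of the case $n=2$ with scalars extended. For $M_k$ this is the product structure in (P2). For $H_*^T(Y_k)$ it is the localization theorem for the subtorus of $T$ whose first two entries agree. So assume $n=2$.

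Write elements of $\mathcal R$ as pairs, and put $\bar x=x_1-x_2$ and $\bar y=y_1-y_2$, so $J=(\bar x,\bar y)$. The fibre product consists of two copies of $X$ glued along the exceptional divisor. Its sections are the pairs in $J^{k-1}\oplus J^{k-1}$ that agree modulo $J^k$. The image of $M_k$ is therefore
$$\bar x^{-k}\bigl(J^{k-1}\cdot(1,-1)+J^k\cdot(1,0)\bigr).\tag{3}$$

On the other side, every lattice in $L$ is uniquely of the form
$$y^m\bigl(\mathbb C[[t]]\cdot(1,c)+t^jL\bigr),\qquad m\in\mathbb N^2,\quad j\ge0,\quad c\in(\mathbb C[t]/t^j)^\times .$$
It can serve as $\Lambda_0$ exactly when $j\le k$. If $j<k$, every $\Lambda_1$ is allowed. If $j=k$, exactly one is allowed. This stratifies $Y_k$ by $(m,j)$. The pure part of the homology of a stratum is generated over $S$ by its fundamental class and, for $j<k$, the product of that class with $c_1(\Lambda_0/\Lambda_1)$.

For $m=0$, compactify the strata by the towers of $\mathbb P^1$-bundles that parametrize chains $L\supset L_1\supset L_2\supset\cdots$ with one-dimensional quotients. Take $(\Lambda_0,\Lambda_1)=(L_j,L_{j+1})$ for $j<k$, and $(L_k,tL_{k-1})$ for $j=k$. The localization formula on these towers shows that $H_*^T(Y_k)$ is generated over $R$ by
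$$\frac{\bar y^j}{\bar x^{j+1}}(1,-1),\quad\frac{\bar y^j}{\bar x^{j+1}}(x_1,-x_2)\quad(j<k),\qquad\frac{\bar y^{k-1}}{\bar x^{k}}(y_2,-y_1).$$
These elements generate (3), which proves the isomorphism.

In particular $M_k$ is free over $S$. Exchanging the coordinates of the plane gives freeness over $\mathbb C[y_1,\dots,y_n]$. ∎

## 5. The Garsia–Procesi filtration

**Theorem 5.1.** *The module $N_k=M_k/(y_1,\dots,y_n)M_k$ has a filtration by graded $S\rtimes W$-submodules, finite in each degree, whose quotients are Garsia–Procesi rings with shifted gradings.*

*Proof.* Following [CM], consider the open set
$$Y_k^\circ=Y_k\setminus\bigcup_iy_iY_k .$$
A chain lies in $Y_k^\circ$ when the image of $\Lambda_0$ in $V=L/tL$ lies in no coordinate hyperplane. Equivalently, this image generates $V$ under $s$. We compute the homology of $Y_k^\circ$ by refining the Hessenberg paving.

**Step 1: the strata.** Fix an orbit, with $T$-fixed chain $\Lambda_\bullet$ and with $B,\mathfrak h$ as in §4. Let $F$ be the image of $\Lambda_0$ in $V$, let $l=\dim F$, and let $P\supset B$ be the stabilizer of $F$.

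Since $F[[t]]\subset\Lambda_0$, every $\xi\in\operatorname{Hom}(V,F)$ satisfies $t^k\xi\Lambda_0\subset t\Lambda_0$. Thus
$$\operatorname{Hom}(V,F)\subset\mathfrak h.\tag{4}$$
Let $E=\operatorname{Hom}(V,V/F)$, and write $\xi\mapsto\bar\xi$ for the projection $\operatorname{End}V\to E$.

If $O_s$ is the conjugacy class of $s$, then
$$[T\backslash\mathrm{Hess}_s]=\bigl[\{(\xi,pB)\in O_s\times P/B:p^{-1}\xi p\in\mathfrak h\}/P\bigr].$$
The part coming from $Y_k^\circ$ is the locus where $F$ generates $V$ under $\xi$. This condition depends only on $\bar\xi$. By (4), the condition $p^{-1}\xi p\in\mathfrak h$ also involves $\xi$ only through $\bar\xi$.

By the Kronecker–Brunovský normal form [Bru], the $P$-orbits of generating elements of $E$ are indexed by the partitions $\nu$ of $n$ with $l$ parts. A representative is $\bar e$, where $e$ is nilpotent with Jordan chains
$$e_{i,0}\mapsto e_{i,1}\mapsto\dots\mapsto e_{i,\nu_i-1}\mapsto0,\qquad F=\langle e_{1,0},\dots,e_{l,0}\rangle .$$
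The corresponding stratum of the stack above is $[(\Sigma_s\times\Omega)/A]$, where
$$\Sigma=e+\operatorname{Hom}(V,F),\qquad\Sigma_s=\Sigma\cap O_s,\qquad\Omega=\{pB:p^{-1}\cdot\bar e\in\bar{\mathfrak h}\},$$
and $A$ is the stabilizer of $\bar e$ in $P$. The group $A$ is connected, because it is the automorphism group of the Kronecker module $V\rightrightarrows V/F$. Neither $\Omega$ nor $A$ depends on $s$.

**Step 2: $H^*(\Sigma_s)=R_\nu$.** A matrix that commutes with $\xi\in\Sigma$ and kills $F$ is zero, since $F$ generates $V$. By the trace pairing, this says that $\Sigma$ is transverse to every conjugacy class.

Let $\widetilde\Sigma$ consist of the triples $(\xi,V_\bullet,c)$, where $\xi\in\Sigma$ preserves the full flag $V_\bullet$ and acts on $V_i/V_{i-1}$ by $cs_i$. By transversality and Grothendieck's simultaneous resolution, $c:\widetilde\Sigma\to\mathbb C$ is smooth. Its fibre over $1$ is $\Sigma_s$.

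Let $\rho(u)e_{i,j}=u^je_{i,j}$. The action $\xi\mapsto u\rho(u)^{-1}\xi\rho(u)$ of $\mathbb C^*$ contracts $\Sigma$ to $e$. It lifts to $\widetilde\Sigma$ and scales $c$ with weight one. Both $\widetilde\Sigma$ and its zero fibre $\widetilde\Sigma_0$ are proper over $\Sigma$. So restriction identifies the cohomology of each with that of the Springer fibre of $e$, which is $R_\nu$.

The normal bundle of $\widetilde\Sigma_0$ is trivial, so the Gysin map $H^{*-2}(\widetilde\Sigma_0)\to H^*(\widetilde\Sigma)$ vanishes. The complement of $\widetilde\Sigma_0$ is $\Sigma_s\times\mathbb C^*$. Its cohomology is therefore free over $H^*(\widetilde\Sigma)$ on $1$ and $dc/c$. Passing to the quotient by $dc/c$ shows that restriction is an isomorphism $R_\nu\to H^*(\Sigma_s)$.

Under this isomorphism the $x_i$ are the Chern classes of the eigenlines of $\xi$. These are the classes through which $H_T^*(\mathrm{pt})$ acts.

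**Step 3: $\Omega$ is paved by affine spaces.** We use the method of De Concini–Lusztig–Procesi [DLP]. Call $j$ the *level* of $e_{i,j}$.

The annihilator of the tangent space to $P\bar e$ consists of the matrices $\zeta$ with
$$\zeta F=0,\qquad[e,\zeta]F=0,\qquad[e,\zeta]V\subset F .$$
Such a $\zeta$ kills levels $0$ and $1$, and satisfies $\zeta e_{i,j+1}\in e\zeta e_{i,j}+F$. By induction on $j$, it lowers level by at least two. Hence the tangent space contains every element of $E$ that raises level by at most one.

Choose $N>2l$, and let $\chi$ be the cocharacter giving $e_{i,j}$ weight $Nj+i$. Let $B'\subset P$ be the Borel subgroup of nonpositive weights. The vector $\bar e$ has weight $N$, and the tangent space contains the subspace $E_{\le N}$ of weights at most $N$. By homogeneity, $B'\bar e$ is open in $E_{\le N}$.

For a $B'$-orbit $C\subset P/B$, the variety
$$\{(\sigma,pB)\in E_{\le N}\times C:p^{-1}\cdot\sigma\in\bar{\mathfrak h}\}$$
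is a homogeneous vector bundle over $C$. Its equivariant projection to $E_{\le N}$ is smooth over the open orbit. So the fibre $\Omega\cap C$ is smooth. It is also closed in $C$ and stable under $\chi$, which contracts $C$ to a point. It is therefore empty or an affine space.

**Step 4: the filtration.** By Steps 2 and 3, $\Sigma_s\times\Omega$ has pure Borel–Moore homology in even degrees. So the spectral sequence for the map to $BA$ degenerates. The homology $Q$ of the stratum is pure, even and free over $H^*(BA)$, and, up to a shift,
$$Q/H^{>0}(BA)Q\cong R_\nu\otimes H_*(\Omega).\tag{5}$$

By parity, the long exact sequences of the stratification split into short ones. Hence $H_*^T(Y_k^\circ)$ is pure and is filtered by shifts of these modules $Q$. Exactness on pure parts now gives
$$H_*^T(Y_k^\circ)=H_*^T(Y_k)\Big/\sum_iy_iH_*^T(Y_k)=N_k,$$
an identity also proved in [CM].

It remains to check the action of $W$. Fix the colength. The finitely many strata vary in $(T\rtimes W)$-equivariant families with $s$. Over a dense open set of unordered eigenvalues, their homology groups form local systems, compatibly with the exact sequences. Choose $s$ in this set.

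Monodromy acts on $H_*^T(Y_k)$ through $W$, so the filtration is $W$-stable and $W$ acts on each $Q$ by monodromy. This action commutes with $H^*(BA)$, because the map to $BA$ is defined on the whole family. On (5) it is trivial on $H_*(\Omega)$. It acts on $H^*(\Sigma_s)$ by ring automorphisms permuting the $x_i$, which is the standard action on $R_\nu$.

Filtering each $Q$ by the powers of $H^{>0}(BA)$ completes the proof. ∎

## 6. Proofs of Theorems A and B

By Proposition 4.1, $\operatorname{Tor}^R_i(M_k,\mathbb C)=\operatorname{Tor}_i^S(N_k,\mathbb C)$. Proposition 3.1 and Theorem 5.1 therefore give
$$\operatorname{Hom}_W\bigl(V_\lambda,\operatorname{Tor}_i^R(M_k,\mathbb C)\bigr)=0\qquad\text{for }i<b(\lambda).\tag{6}$$
By (P4),
$$\operatorname{Hom}_W\bigl(V_\lambda,\operatorname{Tor}_i^R(M_k,\mathbb C)\bigr)=\mathbb H^{-i}\bigl(\mathbf H,\mathcal E_\lambda\otimes\mathcal P(k-1)\bigr).\tag{7}$$

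**Proof of Theorem A.** Write $a,b,d$ for the statistics of $\lambda$. For $k\gg0$, the right side of (7) is the space of sections of $\mathcal H^{-i}(\mathcal E_\lambda)\otimes\mathcal P(k-1)$, and these sections generate that sheaf. By (6), $\mathcal E_\lambda$ lies in cohomological degrees at most $-b$.

Likewise $\mathcal E_{\lambda'}$ lies in degrees at most $-a$. Its support has codimension at least $n+d$ by Lemma 2.1. Hence $R\mathcal Hom(\mathcal E_{\lambda'},\mathcal O)$ lies in degrees at least $a+n+d$. By (1), $\mathcal E_\lambda$ lies in degrees at least
$$a+n+d-2n=-b.$$

So $\mathcal E_\lambda=\mathcal G_\lambda[b]$ for a sheaf $\mathcal G_\lambda$. Put $\mathcal F_\lambda=\mathcal G_{\lambda'}(-1)$. The two isomorphisms in (1) become
$$\Psi(\mathcal O_0\otimes V_\lambda)\cong\mathcal F_\lambda[a],\qquad R\mathcal Hom(\mathcal F_\lambda,\mathcal O)\cong\mathcal F_{\lambda'}(1)[-n-d].$$
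The sheaf $\mathcal F_\lambda$ is nonzero because $\Psi$ is an equivalence. The second formula shows that it is Cohen–Macaulay of codimension $n+d$. The support statement is Lemma 2.1. ∎

**Proof of Theorem B.** The right side of (7) is now $H^{b(\lambda)-i}(\mathcal P\otimes\mathcal F_{\lambda'}(k))$. It vanishes for $i>b(\lambda)$ for degree reasons, and for $i<b(\lambda)$ by (6). This proves the vanishing in (1) and (2). Under Proposition 4.1, statement (2) is exactly Conjecture A of [CM].

The equivalence respects the action of $(\mathbb C^*)^2$ on the plane. By (P3) and localization, it takes tensoring by $\mathcal O(1)$ to $\nabla$ on Frobenius series. This gives the character in (1).

The sign component of $M_k$ for the second factor is $J^k\otimes\mathrm{sgn}^k$, so (2) implies (3). ∎

## 7. Proof of Theorem C

We first identify the possible components. We then express the cycle of $\mathcal F_\lambda$ as a determinant, and evaluate that determinant by a Pieri rule.

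### 7.1. The varieties $Z_v$

Put $Z^{(d)}=\{I\in Z:I\subset\mathfrak m^d\}$. Let $I=(f,g)$, with $f=f_1\cdots f_d$, be an ideal as in the definition of $Z_v$. Choose coordinates so that no branch is tangent to $y=0$, and take $f,g$ polynomial.

The tangent space of $\mathbf H$ at $I$ is $(\mathbb C[x,y]/I)^2$. So nearby pairs of polynomials of large bounded degree map submersively to $\mathbf H$, by taking their zero schemes near the origin. We use this as an analytic chart.

In this chart the condition $I\subset\mathfrak m^d$ is linear, of codimension $d(d+1)$. On that linear subspace, $f$ has $d$ branches varying analytically, each parametrized by $y$. The function $g/y^d$ has $v_i-d$ zeros near the origin on the $i$-th branch. These zeros define a map
$$\{f,g\in\mathfrak m^d\}\longrightarrow\prod_i\mathrm{Sym}^{v_i-d}\mathbb C.\tag{8}$$
This map is a submersion. Indeed, the conductor of an ordinary $d$-fold point is $\bigoplus_iy^{d-1}\mathbb C\{y\}$, so the terms of $g$ of order at least $d$ can be varied independently on the branches.

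The fibre of (8) over zero is the preimage of $Z^{(d)}$. It has codimension $d(d+1)+n-d^2=n+d$. Thus $Z^{(d)}$ is smooth of dimension $n-d$ at $I$, and agrees with $Z_v$ near $I$. The parameter space in the definition of $Z_v$ is irreducible, so $Z_v$ is a component of $Z^{(d)}$.

The ideal $I$ determines $v$. Modulo a high power of $\mathfrak m$, the generating pairs of $I$ whose first member has an ordinary $d$-fold point form a Zariski open subset of a vector space. The multiset of intersection numbers is locally constant on this connected set. So the $Z_v$ are distinct.

By Briançon and Iarrobino [Bri, I], the ideals of order $r$ with a given Hilbert function $(h_j)$ form an irreducible variety of dimension
$$n-\sum_{j\ge r}\binom{h_{j-1}-h_j+1}{2}.$$
The components of $Z^{(d)}$ of dimension $n-d$ therefore correspond to the Hilbert functions of order $d$ with all drops at most one. By transposition, these correspond to the partitions of $n$ with $d$ parts differing by at least two. Subtracting $(d-1,d-3,\dots,1-d)$ matches those partitions with our $v$.

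Hence the $Z_v$ are all the components of dimension $n-d$. By Theorem A, the cycle of $\mathcal F_\lambda$ is a combination of them.

### 7.2. A determinant formula

For $\nu\in\mathbb Z_{>0}^r$ with sum $n$, let $\widetilde{\mathcal L}_\nu\subset\mathbf H\times\mathbb C^r$ be the closure of the set of pairs $(I,\xi)$ such that $I$ consists of schemes of lengths $\nu_i$ at distinct points $(\xi_i,0)$. It is irreducible of dimension $n$.

Its fibre over $\xi=0$ lies in the union of the cells $C_\mu$ with $\mu\le\nu$ in dominance order, where $\nu$ is sorted. This union has dimension $n-r$. So the equations $\xi=0$ intersect $\widetilde{\mathcal L}_\nu$ properly. Let $\mathfrak q_\nu$ be the intersection cycle. It is symmetric in $\nu$. If the parts of $\nu$ are distinct, then $\overline{C_\nu}$ has coefficient one in $\mathfrak q_\nu$, because $\xi$ is the bundle projection on $\mathcal L_\nu$.

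**Lemma 7.1.** *Put $a_i=\lambda_i-i$ and $b_i=\lambda'_i-i$ for $i\le d=d(\lambda)$. The cycle of $\mathcal G_\lambda$ is*
$$\sum_{\sigma\in S_d}\mathrm{sgn}(\sigma)\,\mathfrak q_{(a_1+b_{\sigma(1)}+1,\ \dots,\ a_d+b_{\sigma(d)}+1)}.\tag{9}$$
*This expression is unchanged by transposing $\lambda$, so it is also the cycle of $\mathcal F_\lambda$.*

*Proof.* We work in Grothendieck groups of coherent sheaves, tensored with $\mathbb C$. Let $w\in W$ have cycle type $\nu$, with $r$ parts, and let $\mathbb C^r\subset\operatorname{Spec}S$ be its fixed subspace. With $\mathcal N$ as in Lemma 2.1, let $\tau$ be the trace of $w$ on $\mathcal N\otimes^L_S\mathcal O(\mathbb C^r)$. This is a class on $\mathbf H\times\mathbb C^r$. Its derived restriction to $\xi=0$ is the trace of $w$ on $\mathcal P\otimes_R^L\mathbb C$.

The class $\tau$ is supported on $\widetilde{\mathcal L}_\nu$ together with subvarieties on which some $\xi_i-\xi_j$ vanishes. By the chart (2), its multiplicity along $\widetilde{\mathcal L}_\nu$ is
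$$\det(1-w\mid\mathbb C^n/\mathbb C^r)=\prod_i\nu_i.$$
Derived restriction to a principal divisor kills the class of a subvariety contained in it, and otherwise lowers dimension by one. Therefore
$$\operatorname{tr}(w\mid\mathcal P\otimes^L_R\mathbb C)\equiv\Bigl(\prod_i\nu_i\Bigr)\mathfrak q_\nu$$
modulo classes on $Z$ of dimension less than $n-r$.

The class of $\mathcal E_\lambda$ is obtained from $s_\lambda$ by replacing each power sum $p_\nu$ by this trace. As in [CS], we extract the shortest terms from Giambelli's formula $s_\lambda=\det(s_{(a_i|b_j)})$, using
$$s_{(a|b)}=(-1)^b\frac{p_{a+b+1}}{a+b+1}+(\text{products of at least two power sums}).$$
Since $\sum b_i=b(\lambda)$, the class of $\mathcal G_\lambda$ agrees with (9) modulo dimension less than $n-d$. By Riemann–Roch, the two cycles agree in the rational Chow group of $Z$.

Both cycles are combinations of closures of cells $C_\mu$ with $d$ parts. For $\mathcal G_\lambda$ this follows from Lemma 2.1. Cell closures are linearly independent in the Chow group, so the cycles are equal. ∎

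Let $\varphi(z_1,\dots,z_d)$ be a symmetric polynomial, homogeneous of degree $n-d^2$. Define a cycle $\mathfrak q(\varphi)$ by substituting $z^\nu\mapsto\mathfrak q_\nu$ in
$$\frac1{d!}\,z_1\cdots z_d\prod_{i<j}(z_i-z_j)^2\,\varphi .$$
By the bialternant formula, (9) equals $\mathfrak q(s_\alpha s_\beta)$. Taking $\beta=\varnothing$ and using linearity, we can write
$$\mathfrak q(\varphi)=\sum_vc_v(\varphi)[Z_v]$$
for every $\varphi$. Extend $c_v$ symmetrically to unsorted $v$, and put $c_v=0$ if some $v_i<d$. It remains to show that $c_v(\varphi)$ is the coefficient of $z^v$ in $(z_1\cdots z_d)^d\varphi$.

For $\varphi=1$, the only available component is $Z_{(d,\dots,d)}$. The identity term of (9) has index $(2d-1,\dots,3,1)$, and every other index is strictly smaller in dominance order. So the cycle contains a cell closure with coefficient one, and
$$c_{(d,\dots,d)}(1)=1.\tag{10}$$

### 7.3. A Pieri rule

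**Lemma 7.2.** *With $\epsilon_i$ the standard basis of $\mathbb Z^d$, we have $c_v(p_k\varphi)=\sum_{i=1}^dc_{v-k\epsilon_i}(\varphi)$.*

*Proof.* Let $n=|v|$. We work over the open set $\{\ell\le d\}\subset\mathbf H$, which contains the generic point of $Z_v$.

Given a variety $C$ parametrizing subschemes of length $n-k$, add a scheme of length $k$ supported at a disjoint point $p\in\mathbb C^2$. Let $C*k$ be the closure of the resulting family, remembering $p$. Extend this operation linearly to cycles. We claim that
$$\operatorname{div}(y(p))\cdot(\mathfrak q_\nu*k)=\sum_i\mathfrak q_{\nu+k\epsilon_i}\qquad(\nu\in\mathbb Z_{>0}^d,\ |\nu|=n-k).\tag{11}$$

Consider $\widetilde{\mathcal L}_\nu*k$, remembering $\xi$ as well. It has dimension $n+1$, and $\ell=d$ on it by semicontinuity. If $y(p)=0$, then $p$ must be one of the points $(\xi_i,0)$, since otherwise $\ell>d$. So the $d+1$ equations $\xi=0$ and $y(p)=0$ cut out punctual ideals with $\ell=d$. These form a set of dimension at most $n-d$. The intersection is therefore proper, and can be computed in either order.

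Imposing $\xi=0$ first gives $\mathfrak q_\nu*k$. This is clear where $p\ne0$, and the locus $p=0$ is too small to contribute a component.

Now impose $y(p)=0$ first. Each component has dimension $n$ and is finite over its image in $\mathbf H$. So it dominates a stratum $\mathcal L_\mu$ with $d$ parts, and the $\xi_i$ are generically distinct on it. The components are thus the $\widetilde{\mathcal L}_{\nu+k\epsilon_i}$. Each has multiplicity one: in the chart (2) for the $i$-th cluster, the family is given by $h(y)=y^{\nu_i}(y-y(p))^k$, and $y(p)$ is a coordinate. Imposing $\xi=0$ now proves (11).

By linearity, (11) gives
$$\operatorname{div}(y(p))\cdot(\mathfrak q(\varphi)*k)=\mathfrak q(p_k\varphi).$$
We compute the left side in the chart of §7.1, at a general point of $Z_v$.

There $Z_{v'}*k$ has one branch for each $i$ such that $v-k\epsilon_i$ is a rearrangement of $v'$. This branch is the preimage under (8) of the curve on which $k$ zeros in the $i$-th factor move together to $y(p)$, while all other zeros stay at the origin. There are no further branches, because by §7.1 the ideal left at the origin lies on exactly one component, the one given by its intersection numbers.

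Since (8) is a submersion, each branch is smooth, and $y(p)$ vanishes on it to order one along $Z_v$. Summing over $v'$ proves the lemma. ∎

The coefficient of $z^v$ in $(z_1\cdots z_d)^d\varphi$ satisfies the same recursion and the same initial condition (10). Power sums generate the symmetric polynomials, so this coefficient equals $c_v(\varphi)$. Taking $\varphi=s_\alpha s_\beta$ proves Theorem C. ∎
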